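\documentclass[12pt, reqno]{amsart}
\usepackage{a4,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\ad{{\rm ad}}
\def\Ad{{\rm Ad}}
\def\tr{{\rm tr}\,}
\def\vol{{\rm vol}}
\def\a{{\mathfrak{a}}}
\def\m{{\mathfrak{m}}}
\def\p{{\mathfrak{p}}}
\def\k{{\mathfrak{k}}}
\def\g{{\mathfrak{g}}}
\def\C{{\mathbb{C}}}
\def\R{{\mathbb{R}}}
\def\F{{\mathbb{F}}}
\def\cR{{\mathcal R}}
\def\cO{{\mathcal O}}

\begin{document}

\title[Minimal entropy in higher rank]{A dimension-free minimal entropy inequality for locally symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed manifold covered by an irreducible symmetric space $X$ of non-compact type. The minimal entropy conjecture states that the locally symmetric metric minimizes the normalized volume entropy of $M$. We prove this inequality up to an absolute multiplicative constant. When $\dim X$ is large the constant can be taken to be $0.9$, whatever the rank, and $0.967$ for the symmetric spaces of $SL_N$. It tends to $1$ as $({\rm rank}\,X)^2/\dim X\to0$. We do not obtain the conjectured constant $1$. We also treat products, maps of arbitrary degree and the simplicial volume.
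\end{abstract}
\maketitle

\section{Introduction}

The volume entropy $h(g)$ of a closed Riemannian $n$-manifold $(M,g)$ is the exponential growth rate of the volume of balls in its universal covering. The normalized entropy
$$E(g):=h(g)\,\vol(M,g)^{1/n}$$
does not change when $g$ is rescaled.

Let $M$ be a compact quotient of a symmetric space of non-compact type $X=X_1\times\dots\times X_l$, with irreducible factors $X_i$ of dimension $n_i$. Denote by $g_0$ the locally symmetric metric for which every $X_i$ has entropy $\sqrt{n_i}$. If $X$ is irreducible, then $g_0$ is the only such metric up to scale. The minimal entropy conjecture goes back to A. Katok and M. Gromov. In the form considered by G. Besson, G. Courtois and S. Gallot and by C. Connell and B. Farb (\cite{BCG96}, \cite{CoFa03a}), it asserts that
\begin{equation}\label{CONJ}
E(g)\ge E(g_0)\qquad\hbox{for every Riemannian metric $g$ on $M$.}
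\end{equation}
It was proved for surfaces in \cite{Kat82}, in rank one in \cite{BCG95} (see also \cite{Rua24}), for products of rank one spaces of dimension at least three in \cite{CoFa03a}, and for products of hyperbolic planes in \cite{Mer16}.

For irreducible spaces of higher rank, the bounds known to us have the form $E(g)\ge c\,E(g_0)$, with $c>0$ depending on $X$. One is obtained with the barycenter method in \cite{CoFa03b}, where the degenerate directions are handled by an eigenvalue matching argument whose constants depend on the dimension. Another follows from \cite{Gro82} and from the positivity of the simplicial volume $\|M\|$, due to J.-F. Lafont and B. Schmidt (\cite{LaSc06}, see also \cite{Buc07}). These arguments do not show that $c$ stays away from zero as $X$ varies.

Here we show that it does, and that in high dimension it is close to~$1$. This falls short of (\ref{CONJ}), which we do not prove for any new space.

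Call an irreducible space {\it small} if it is one of
$$H^2_\R,\qquad H^2_\C,\qquad SL_3(\R)/SO(3),\qquad SO_0(2,3)/SO(2)\times SO(3).$$
To every other irreducible space $X$ we attach a number $c(X)\in(0,1]$ (Def.~\ref{ADMISSIBLE}). Formula (\ref{EXPLICIT}) bounds it from below in terms of the restricted roots. Write $\sigma_n$ for the volume of the unit $n$-sphere.

\bigskip
\noindent
{\bf Theorem.}
{\sl Let $(M,g_0)$ be a closed, connected, oriented $n$-manifold covered by $X_1\times\dots\times X_l$, where no factor is small. Define $c$ by $c^n=\prod_i c(X_i)^{n_i}$.

\medskip\noindent
{\bf (a)} For every closed, connected, oriented Riemannian $n$-manifold $(Y,g)$ and every continuous map $f:Y\to M$, one has
$$E(g)\ \ge\ c\,|\deg f|^{1/n}\,E(g_0).$$

\medskip\noindent
{\bf (b)} As $X$ ranges over the irreducible spaces,
$$\liminf_{\dim X\to\infty}c(X)\ \ge\ \frac{\sqrt6}{e}\ >\ 0.901 .$$
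In particular $c$ is bounded below by a positive absolute constant. Moreover $c(X)\to1$ along every sequence such that $({\rm rank}\,X)^2/\dim X\to0$.

\medskip\noindent
{\bf (c)} If $X$ is the symmetric space of $SL_N(\F)$, with $\F=\R,\C$ or $\mathbb H$, and $N$ is large enough, then $c(X)>0.967$.

\medskip\noindent
{\bf (d)} The simplicial volume of $M$ satisfies
$$\|M\|\ \ge\ \frac{2\,c^n}{n^{n/2}\sigma_n}\,E(g_0)^n .$$
In particular $\|M\|^{1/n}\ge0.21\,E(g_0)$ if $l=1$ and $n$ is large enough.}

\bigskip
The four small spaces are covered individually by the earlier results (Rem.~\ref{SMALL}). Hence (\ref{CONJ}) holds up to an absolute constant for every irreducible $X$. The order of growth in (d) cannot be improved in general, since for real hyperbolic manifolds $\|M\|^{1/n}/E(g_0)\to1/e$ (cf. \cite{HaMu81}).

The proof goes as follows. The barycenter method reduces (a) and (d) to an upper bound for $(\det S)^{1/2}/\det A$. Here $S$ is an average of squares of differentials of Busemann functions and $A$ is the corresponding average of Hessians. In rank one $A$ is determined by $S$, but in higher rank it is not. Our starting point is that, for the Killing metric, the Hessian $A_H$ of the relevant Busemann function has spectrum in $[0,1)$. Thus
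$$A_H=A_H^2+A_H(I-A_H)$$
is a sum of two non-negative operators, and these have the same trace. The average of the first summand is the image of $S$ under a multiple of a doubly stochastic map $\cR$, given by the curvature. We expand the determinant of the sum in principal minors, and bound each minor of $\cR(S)$ by Jensen's inequality. The flat directions are absorbed by the same computation, so no matching argument is needed.

Section 2 contains the facts on restricted roots and Busemann functions. The map $\cR$ is introduced in Section 3, and the determinant inequality is proved in Section 4. In Section 5 it is applied to barycenter maps. Section 6 deals with the asymptotics of the constants. The theorem is proved in Section 7, except for part (c), which is the subject of Section 8. A one-variable inequality is checked in the Appendix.

\section{Preliminaries}\label{PRELIMINARIES}

Except in Section \ref{BARYCENTERS} and in the proof of (a) and (d), $X=G/K$ is irreducible, of dimension $n$ and rank $r$. For the structure theory and the classification we refer to \cite{Hel78}.

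Let $\g=\k\oplus\p$ be the Cartan decomposition, $\theta$ the Cartan involution and $B$ the Killing form. We endow $\g$ with the inner product $-B(\,\cdot\,,\theta\,\cdot\,)$, and $X$ with the induced metric, which we call the Killing metric. Fix a maximal abelian subspace $\a\subset\p$ and a system $\Sigma^+$ of positive restricted roots, with multiplicities $m_\alpha$. There is an orthogonal decomposition
$$\textstyle\p=\a\oplus\bigoplus_{\alpha\in\Sigma^+}\p_\alpha,\qquad\dim\p_\alpha=m_\alpha,$$
such that $\ad_\xi^2$ acts on $\p_\alpha$ by $\alpha(\xi)^2$, for $\xi\in\a$. All sums over $\alpha$ are taken over $\Sigma^+$. The definition of $B$ gives
\begin{equation}\label{KILLING}
\textstyle2\sum_\alpha m_\alpha\,\alpha(\xi)^2=|\xi|^2,\qquad\xi\in\a .
\end{equation}
Let $H_0\in\a$ be the vector dual to $2\rho=\sum_\alpha m_\alpha\alpha$. The entropy of the Killing metric is $h:=|H_0|$. Set
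$$x_\alpha:=\alpha(H_0),\qquad y_\alpha:=\frac{2n}{h^2}\,x_\alpha(1-x_\alpha),\qquad\delta:=\max_\alpha|\alpha|^2 .$$

\begin{lem}\label{ROOTS} The following hold.
\begin{itemize}
\item[(i)] $0<x_\alpha<1$, for every $\alpha\in\Sigma^+$.
\item[(ii)] $\sum_\alpha m_\alpha x_\alpha=h^2$ and $\sum_\alpha m_\alpha x_\alpha(1-x_\alpha)=h^2/2$.
\item[(iii)] Both $r/n$ and $\delta$ tend to $0$ as $n\to\infty$.
\item[(iv)] If $X$ is not small, then $\delta\le1/4$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Since $H_0$ lies in the open positive chamber, $x_\alpha>0$. Choose orthonormal bases $\{\xi_i\}$ of $\a$, $\{U_j\}$ of the centralizer $\m$ of $\a$ in $\k$, and $\{E_s\}$ of the sum of the positive root spaces, the last one consisting of root vectors. Put $F_s=-\theta E_s$. Then $\ad_{F_s}=\ad_{E_s}^*$ and $\sum_s[E_s,F_s]=H_0$. The Casimir operator of $B$ acts on $\g$ as the identity, so that
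$$\textstyle I=\sum_i\ad_{\xi_i}^2+\ad_{H_0}-\sum_j\ad_{U_j}^2+2\sum_s\ad_{E_s}^*\ad_{E_s}.$$
The last two terms are non-negative operators. Evaluating on a unit root vector of $\alpha$ gives $1\ge|\alpha|^2+x_\alpha$.

(ii) The first identity is the definition of $H_0$. The second follows from it and from (\ref{KILLING}) with $\xi=H_0$.

(iii) An irreducible root system has at least $r(r+1)/2$ positive roots, hence $r^2\le2n$. Taking the trace of (\ref{KILLING}) gives $\sum_\alpha m_\alpha|\alpha|^2=r/2$. As $|\alpha|^2\ge\delta/4$ for every root, we obtain $\delta\le2r/(n-r)$.

(iv) The highest root $\gamma$ satisfies $|\gamma|^2=\delta$, and $\langle\alpha,\gamma\rangle\in\{0,\delta/2\}$ for the other positive roots. Let $d$ be the total multiplicity of those with $\langle\alpha,\gamma\rangle=\delta/2$. By (\ref{KILLING}) one has $1/(2\delta)=m_\gamma+d/4$. Thus $\delta>1/4$ forces $m_\gamma=1$ and $d\le3$. This excludes $r\ge3$ and type $G_2$. The tables of multiplicities in rank one and two then leave the four small spaces.
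\end{proof}

Let $\cO:=\Ad_KH_0$. For $H\in\cO$, denote by $A_H$ the non-negative square root of $\ad_H^2|_\p$. The operator $A_{H_0}$ vanishes on $\a$ and equals $x_\alpha$ on $\p_\alpha$.

We identify the Furstenberg boundary $\partial_FX$ with the $G$-orbit of the endpoint of the ray $\exp(tH_0)K$. For $\omega\in\partial_FX$, let $b_\omega$ be $h$ times a Busemann function of $\omega$. Given $x\in X$, identify $T_xX$ with $\p$ by means of an element of $G$. Then (cf. \cite{CoFa03b})
\begin{equation}\label{BUSEMANN}
\nabla b_\omega(x)=-H,\qquad{\rm Hess}\,b_\omega(x)=A_H,
\end{equation}
where $\omega\mapsto H$ is a diffeomorphism of $\partial_FX$ onto $\cO$.

\section{The curvature map $\cR$}\label{CURVATURE}

For $\xi\in\p$, write $\xi\otimes\xi$ for the operator $\langle\xi,\cdot\,\rangle\xi$.

\begin{defi}
The map $\cR$ is the linear endomorphism of the space of symmetric operators on $\p$ determined by
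$$\cR(\xi\otimes\xi)=2\,\ad_\xi^2|_\p .$$
\end{defi}

This is well posed, because the right-hand side is quadratic in $\xi$. In the sequel $\Pi_V$ denotes the orthogonal projection onto a subspace $V\subset\p$.

\begin{lem}\label{STOCHASTIC}
The map $\cR$ is self-adjoint with respect to the trace form. It preserves non-negativity and the trace, and $\cR(I)=I$. Moreover
$$\cR(\Pi_\a)\le2\delta I\qquad\hbox{and}\qquad\cR(\xi\otimes\xi)\le2\delta|\xi|^2I .$$
\end{lem}

\begin{proof}
The quantity $\langle\cR(\xi\otimes\xi)\eta,\eta\rangle=2|[\xi,\eta]|^2$ is non-negative and symmetric in $\xi$ and $\eta$. This gives positivity and self-adjointness. Every $\xi\in\p$ is $K$-conjugate to an element of $\a$. Hence $\tr\cR(\xi\otimes\xi)=|\xi|^2$ by (\ref{KILLING}), and the last inequality holds. A self-adjoint map which preserves the trace fixes $I$. Finally, $\cR(\Pi_\a)$ vanishes on $\a$ and equals $2|\alpha|^2$ on $\p_\alpha$.
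\end{proof}

\begin{lem}\label{MINORS}
Let $a$ be a positive definite operator on $\p$ and let $\cR(a)_V$ be the compression of $\cR(a)$ to a subspace $V$. Then
$$\log\det\cR(a)_V\ \ge\ \tr\big(\cR(\Pi_V)\log a\big).$$
\end{lem}

\begin{proof}
Let $\{v_j\}$ be an orthonormal basis of $V$ consisting of eigenvectors of $\cR(a)_V$, and set $D_j=\cR(v_j\otimes v_j)$. By self-adjointness the eigenvalue of $v_j$ is $\tr(D_ja)$. The operator $D_j$ is non-negative and has trace one. So Jensen's inequality, applied in an eigenbasis of $a$, yields $\log\tr(D_ja)\ge\tr(D_j\log a)$. Now sum over $j$.
\end{proof}

\section{The determinant inequality}\label{DETERMINANT}

For a probability measure $\mu$ on $\cO$, set
$$S_\mu:=\int H\otimes H\,d\mu(H),\qquad A_\mu:=\int A_H\,d\mu(H).$$
Given weights $w=(w_\alpha)_{\alpha\in\Sigma^+}$ in $[0,1]$, let $W$ be the operator which equals $1$ on $\a$ and $w_\alpha$ on $\p_\alpha$. Write
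$$\phi(t):=-t\log t-(1-t)\log(1-t),$$
with the convention $0\log0=0$.

\begin{defi}\label{ADMISSIBLE}
A pair $(w,v)$, with $0<v\le1/2$, is admissible if $\cR(W)\le vI$. In this case $\zeta:=v-\frac1n\tr W$ is non-negative, and we define $c(w,v)$ by
$$\log c(w,v):=\frac1n\sum_\alpha m_\alpha\big((1-w_\alpha)\log y_\alpha+\phi(w_\alpha)\big)-\log2+\zeta\log\frac\zeta v .$$
The constant $c(X)$ is the supremum of $c(w,v)$ over all admissible pairs.
\end{defi}

Admissible pairs exist whenever $X$ is not small (see Section \ref{CONSTANT}). The next proof expands a determinant in minors and then uses the variational principle for the entropy. This device is familiar from the theory of Brascamp--Lieb inequalities (cf. \cite{Bar98}).

\begin{prop}\label{MAIN}
If $(w,v)$ is admissible, then for every $\mu$ one has
$$\det A_\mu\ \ge\ \Big(c(w,v)\,\frac h{\sqrt n}\Big)^n(\det S_\mu)^{1/2}.$$
\end{prop}

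\begin{proof}
We may assume that $S_\mu$ is invertible. Put
$$a:=\frac n{h^2}S_\mu,\qquad k:=\frac n{h^2}A_\mu,\qquad P_H:=\frac{2n}{h^2}A_H(I-A_H).$$
Then $\tr a=n$, so that $\log\det a\le0$. We have to prove that
\begin{equation}\label{GOAL}
\log\det k\ \ge\ n\log c(w,v)+\tfrac12\log\det a .
\end{equation}
Since $\cR(H\otimes H)=2A_H^2$, one has
$$2k=\int\big(\cR(a)+P_H\big)\,d\mu(H).$$
By Lemma \ref{ROOTS}(i) and Lemma \ref{STOCHASTIC} the integrand is positive definite. The concavity of $\log\det$ gives
\begin{equation}\label{CONCAVE}
\log\det(2k)\ \ge\ \int\log\det\big(\cR(a)+P_H\big)\,d\mu(H).
\end{equation}

Fix $H=\Ad_uH_0$, with $u\in K$, and put $W_H=\Ad_uW\Ad_u^{-1}$. This does not depend on the choice of $u$, because the stabilizer of $H_0$ in $K$ preserves $\a$ and every $\p_\alpha$. Choose an orthonormal basis $e_1,\dots,e_n$ adapted to the decomposition $\Ad_u\a\oplus\bigoplus_\alpha\Ad_u\p_\alpha$. Then $P_He_j=p_je_j$ and $W_He_j=w_je_j$. The pair $(p_j,w_j)$ equals $(0,1)$ on $\Ad_u\a$ and $(y_\alpha,w_\alpha)$ on $\Ad_u\p_\alpha$.

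For $J\subset\{1,\dots,n\}$ let $V_J$ be the span of the $e_j$ with $j\in J$. By multilinearity
$$\det\big(\cR(a)+P_H\big)=\sum_Jd_J,\qquad d_J:=\det\cR(a)_{V_J}\prod_{j\notin J}p_j\ \ge0 .$$
Consider the probabilities $\pi_J=\prod_{j\in J}w_j\prod_{j\notin J}(1-w_j)$. If $\pi_J>0$, then $J$ contains every index with $p_j=0$, and so $d_J>0$. By Jensen's inequality
$$\log\sum_Jd_J\ \ge\ \sum_{\pi_J>0}\pi_J\log\frac{d_J}{\pi_J}.$$
Now $\sum_J\pi_J\Pi_{V_J}=W_H$ and $-\sum_J\pi_J\log\pi_J=\sum_j\phi(w_j)$. Hence Lemma \ref{MINORS} yields
\begin{equation}\label{POINTWISE}
\log\det\big(\cR(a)+P_H\big)\ \ge\ \tr\big(\cR(W_H)\log a\big)+\sum_\alpha m_\alpha\big((1-w_\alpha)\log y_\alpha+\phi(w_\alpha)\big).
\end{equation}

Set $Z:=vI-\int\cR(W_H)\,d\mu(H)$. The map $\cR$ is $K$-equivariant, so admissibility gives $0\le Z\le vI$. Also $\tr Z=n\zeta$. If $\zeta>0$, one more application of Jensen's inequality shows that
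$$\tr(Z\log a)\ \le\ n\zeta\log\frac{\tr(Za)}{n\zeta}\ \le\ n\zeta\log\frac v\zeta .$$
If $\zeta=0$, then $Z=0$. As $v\le1/2$ and $\log\det a\le0$, in both cases
$$\int\tr\big(\cR(W_H)\log a\big)\,d\mu=v\log\det a-\tr(Z\log a)\ \ge\ \tfrac12\log\det a+n\zeta\log\frac\zeta v .$$
Together with (\ref{CONCAVE}) and (\ref{POINTWISE}), this proves (\ref{GOAL}).
\end{proof}

For the $K$-invariant measure one has $a=k=I$. Therefore $c(X)\le1$.

\section{The Jacobian of the barycenter maps}\label{BARYCENTERS}

In this section $X=X_1\times\dots\times X_l$, $M=\Gamma\backslash X$ and $c$ are as in the theorem. The constructions are those of \cite{BCG95}, \cite{CoFa03b} and \cite{LaSc06}. We recall them in order to keep track of the constants.

Gradients and Hessians are taken with respect to the product of the Killing metrics. The metric $g_0$ is obtained by multiplying the Killing metric of $X_i$ by $h_i^2/n_i$. Thus $h(g_0)=\sqrt n$, and
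\begin{equation}\label{EGO}
E(g_0)^n=n^{n/2}\,\vol(M,g_0).
\end{equation}
For $\omega=(\omega_i)$ in $\partial_FX=\prod_i\partial_FX_i$, put $b_\omega=\sum_ib_{\omega_i}$. Let $\nu_z$ be the probability measure on $\partial_FX$ which is invariant under the stabilizer of $z\in X$, and define
$$\beta(x,z):=\int\big(b_\omega(x)-b_\omega(z)\big)\,d\nu_z(\omega).$$
The function $\beta$ is smooth and invariant under isometries. Its gradient and Hessian in $x$ are uniformly bounded.

The Hessian is positive definite. Indeed $\nu_z$ has full support, and in each factor the common kernel of the operators $A_H$ is a proper $K$-invariant subspace of $\p$, hence zero. Moreover $\beta(\,\cdot\,,z)$ vanishes at $z$ and, by symmetry, has a critical point there. So it is non-negative and proper.

\begin{lem}\label{JACOBIAN}
Fix $x\in X$ and an $n$-dimensional Euclidean space $L$. On a probability space with measure $m$, let $\omega$ be a random point of $\partial_FX$ and $\psi$ a bounded random vector in $L$. Put $H=-\nabla b_\omega(x)$ and assume that $A:=\int{\rm Hess}\,b_\omega(x)\,dm$ is invertible. If $T:L\to T_xX$ satisfies
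$$ATu=\int\langle\psi,u\rangle H\,dm\qquad\hbox{for all }u\in L,$$
then its determinant with respect to $g_0$ satisfies
$$|{\det}_{g_0}T|\ \le\ c^{-n}\det\Big(\int\psi\otimes\psi\,dm\Big)^{1/2}.$$
\end{lem}

\begin{proof}
Let $S=\int H\otimes H\,dm$. With respect to the Killing metric, the Cauchy--Schwarz inequality for Gram determinants gives
$$\det A\,|\det T|\ \le\ (\det S)^{1/2}\det\Big(\int\psi\otimes\psi\,dm\Big)^{1/2}.$$
Let $\mu_i$ be the law of the $i$-th component of $H$. By (\ref{BUSEMANN}), the operator $A$ is block diagonal with blocks $A_{\mu_i}$, and the diagonal blocks of $S$ are the $S_{\mu_i}$. Fischer's inequality gives $\det S\le\prod_i\det S_{\mu_i}$. Then by Proposition \ref{MAIN}
$$(\det S)^{1/2}\ \le\ c^{-n}\det A\ \prod_i(\sqrt{n_i}/h_i)^{n_i}.$$
Passing from the Killing metric to $g_0$ cancels the last product.
\end{proof}

\begin{prop}\label{NATURAL}
Let $f:(Y,g)\to M$ be as in the theorem and let $s>h(g)$. Then $f$ is homotopic to a $C^1$ map $F$ whose Jacobian with respect to $g$ and $g_0$ satisfies
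$$|{\rm Jac}\,F|\le c^{-n}(s/\sqrt n)^n .$$
\end{prop}

\begin{proof}
We may assume that $f$ is smooth. Then a lift $\tilde f:\widetilde Y\to X$ is Lipschitz. For $x\in X$ and $y\in\widetilde Y$ set
$$\Phi(x,y):=\int_{\widetilde Y}e^{-s\,d(y,z)}\,\beta(x,\tilde f(z))\,dz .$$
The integral converges, since $s>h(g)$ and $\beta$ grows at most linearly. The function $\Phi(\,\cdot\,,y)$ is proper and has positive definite Hessian. Let $\widetilde F(y)$ be its unique minimum point.

The function $d(\,\cdot\,,z)$ is $1$-Lipschitz and, for almost every $z$, smooth near a given $y$. By dominated convergence $\nabla_x\Phi$ is of class $C^1$, and by the implicit function theorem so is $\widetilde F$. The map $\widetilde F$ is equivariant with respect to $f_*$. So it descends to a map $F$, which is homotopic to $f$ along geodesics.

Fix $y$ and let $m$ be the probability measure on $\widetilde Y\times\partial_FX$ proportional to $e^{-s\,d(y,z)}\,d\nu_{\tilde f(z)}(\omega)\,dz$. Differentiating the identity $\nabla_x\Phi(\widetilde F(y),y)=0$ shows that $T=d_y\widetilde F$ satisfies the hypothesis of Lemma \ref{JACOBIAN}, with $\psi=-s\nabla_yd(y,z)$. The operator $\int\psi\otimes\psi\,dm$ has trace $s^2$, hence determinant at most $(s^2/n)^n$.
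\end{proof}

Given $z_0,\dots,z_j\in X$, the {\it barycentric simplex} $[z_0,\dots,z_j]$ sends a point $t$ of the standard $j$-simplex to the minimum point of $\sum_it_i\beta(\,\cdot\,,z_i)$. It is a smooth map, by the implicit function theorem.

\begin{prop}\label{SIMPLEX}
Every barycentric $n$-simplex has $g_0$-volume, counted with multiplicity, at most $c^{-n}\sigma_n/2$.
\end{prop}

\begin{proof}
Parametrize the open simplex by $t_i=q_i^2$, with $q$ in the positive orthant of the unit sphere $S^n$. Choose the index $i$ with probability $q_i^2$, and then $\omega$ according to $\nu_{z_i}$. The differential at $q$ satisfies the hypothesis of Lemma \ref{JACOBIAN}, with $L=T_qS^n$ and $\langle\psi,u\rangle=2u_i/q_i$. Since $\int\psi\otimes\psi\,dm=4I$, the Jacobian is at most $2^nc^{-n}$. The orthant has volume $\sigma_n/2^{n+1}$.
\end{proof}

\section{Constant weights}\label{CONSTANT}

Let $X$ be irreducible and not small. By Lemma \ref{ROOTS}(iv), the number
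$$w:=\frac{1-4\delta}{2-4\delta}$$
lies in $[0,1/2)$. Take $w_\alpha=w$ for all $\alpha$, so that $W=wI+(1-w)\Pi_\a$. By Lemma~\ref{STOCHASTIC},
$$\cR(W)\le\big(w+2\delta(1-w)\big)I=\tfrac12I .$$
Thus $(w,1/2)$ is admissible. With
$$\Lambda(X):=-\frac1n\sum_\alpha m_\alpha\log y_\alpha\qquad\hbox{and}\qquad\zeta=\frac12-w-\frac rn(1-w),$$
we obtain
\begin{equation}\label{EXPLICIT}
\log c(X)\ \ge\ -(1-w)\Lambda(X)+\Big(1-\frac rn\Big)\phi(w)-\log2+\zeta\log(2\zeta).
\end{equation}

\begin{prop}\label{LIMIT}
The numbers $\Lambda(X)$ are bounded, and
$$\limsup_{n\to\infty}\Lambda(X)\le2-\log6 .$$
If $r^2/n\to0$, then $\Lambda(X)\to0$.
\end{prop}

\begin{proof}
There are finitely many spaces of each dimension and finitely many exceptional ones. So it suffices to show that every sequence of classical spaces with $n\to\infty$ has a subsequence along which $\Lambda$ has a finite limit with the stated properties.

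Write $Q(x)=x(1-x)$ and ${\rm Av}(F)=\frac1n\sum_\alpha m_\alpha F(x_\alpha)$. By Lemma \ref{ROOTS}(ii) one has $y_\alpha=Q(x_\alpha)/{\rm Av}(Q)$, and therefore
$$\Lambda=(1-r/n)\log{\rm Av}(Q)-{\rm Av}(\log Q).$$
Below $F$ stands for $Q$ or $\log Q$. Both are invariant under $x\mapsto1-x$.

\medskip\noindent
{\bf Case $G=SL_N(\F)$.} The positive roots are the $e_i-e_j$, for $i<j$, with multiplicity $m=\dim_\R\F$. From (\ref{KILLING}) one finds
\begin{equation}\label{TYPEA}
\delta=\frac1{mN},\qquad x_{e_i-e_j}=\frac{j-i}N .
\end{equation}
Hence ${\rm Av}(F)\to\int_0^12(1-x)F\,dx=\int_0^1F\,dx$. This integral equals $1/6$ for $F=Q$ and $-2$ for $F=\log Q$. So $\Lambda\to2-\log6$. In this case $r^2/n$ does not tend to $0$.

\medskip\noindent
{\bf The other classical spaces.} The positive roots are among the $e_i\pm e_j$, $e_i$ and $2e_i$, with respective multiplicities $m\in\{1,2,4\}$, $m'\ge0$ and $m''\in\{0,1,2,3\}$. Put
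$$D:=2m(r-1)+m'+4m'',\qquad u_i:=\frac{m(i-1)+m''}D .$$
Then $|e_i|^2=1/(2D)$ by (\ref{KILLING}), and
$$x_{e_i}=\tfrac12-u_i,\quad x_{e_i-e_j}=u_j-u_i,\quad x_{e_i+e_j}=1-u_i-u_j,\quad x_{2e_i}=1-2u_i .$$
Moreover $n=r\,(D-mr+O(1))$ and $D\to\infty$. After passing to a subsequence, $m$ is constant and $mr/D\to\tau\in[0,1/2]$. One has $\tau=0$ if and only if $r^2/n\to0$. Set $z_\alpha=\min(x_\alpha,1-x_\alpha)$, which is a positive multiple of $1/(2D)$.

Assume $\tau=0$. The roots $e_i$ carry a proportion of the total multiplicity which tends to $1$, and $x_{e_i}\to1/2$ uniformly. For the remaining roots $z_\alpha=O(r/D)$, and each value of $z_\alpha$ occurs with total multiplicity $O(r)$. Their contribution to ${\rm Av}(\log Q)$ is therefore $O\big(\frac rD\log\frac Dr\big)$, which tends to $0$. Hence ${\rm Av}(F)\to F(1/2)$ and $\Lambda\to0$.

Assume $\tau>0$. Now $n$ is comparable with $D^2$, and each value of $z_\alpha$ occurs with total multiplicity $O(D)$. So the roots with $z_\alpha\le\varepsilon$ contribute $O(\varepsilon\log\frac1\varepsilon)$ to ${\rm Av}(\log Q)$, uniformly along the sequence. It follows that the Riemann sums converge, and $\tau(1-\tau){\rm Av}(F)$ tends to
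$$\frac12\int_0^\tau\!\!\int_0^\tau\big(F(|u-u'|)+F(u+u')\big)\,du\,du'+(1-2\tau)\int_0^\tau F(\tfrac12-u)\,du .$$
Equivalently ${\rm Av}(F)\to I_z(F)$, where $z=2\tau$ and
\begin{equation}\label{IZ}
I_z(F):=\frac2{z(2-z)}\Big(\int_0^z(z-x)F(x)\,dx+(1-z)\int_{(1-z)/2}^{(1+z)/2}F(x)\,dx\Big).
\end{equation}
Thus $\Lambda\to\log I_z(Q)-I_z(\log Q)$. By Lemma \ref{CALCULUS} this is at most $2-\log6$.
\end{proof}

\section{Proof of the theorem}\label{PROOF}

\noindent
(a) Integrate the bound of Proposition \ref{NATURAL} over $Y$ and let $s\to h(g)$. This gives
$$|\deg f|\,\vol(M,g_0)\ \le\ c^{-n}n^{-n/2}E(g)^n,$$
and the statement follows from (\ref{EGO}).

\medskip\noindent
(b) By Lemma \ref{ROOTS}(iii), in (\ref{EXPLICIT}) one has $w\to1/2$, $\phi(w)\to\log2$ and $\zeta\to0$ as $n\to\infty$. Since $\Lambda$ is bounded,
$$\log c(X)\ge-\tfrac12\Lambda(X)+o(1).$$
Both asymptotic statements now follow from Proposition \ref{LIMIT} and $c(X)\le1$. Every $c(X)$ is positive, and all but finitely many of them exceed $0.9$. So their infimum is positive. The constant $c$ is a weighted geometric mean of such numbers.

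\medskip\noindent
(c) This is proved in Section \ref{SLN}.

\medskip\noindent
(d) We use Thurston's straightening argument, as in \cite{LaSc06}. Replace each singular simplex of $X$ by the barycentric simplex with the same vertices. This operation commutes with $\Gamma$ and with the face maps. Geodesic homotopies show that the induced chain map on $M$ is chain homotopic to the identity. Hence a real fundamental cycle $\sum_j\lambda_js_j$ is sent to a fundamental cycle made of barycentric simplices. Integrating the volume form over it and using Proposition \ref{SIMPLEX}, we obtain
$$\textstyle\vol(M,g_0)\le\frac12c^{-n}\sigma_n\sum_j|\lambda_j| .$$
By (\ref{EGO}) this is the first inequality. The second follows from (b), since $\sqrt n\,\sigma_n^{1/n}\to\sqrt{2\pi e}$ and $0.9/\sqrt{2\pi e}>0.217$. \qed

\begin{remark}\label{SMALL}
Let $M$ be covered by a small space. By \cite{Gro82} one has $E(g)^n\ge C_n\|M\|$ with $C_n>0$, and the ratio $\|M\|/\vol(M,g_0)$ depends only on the universal covering. This ratio is positive by \cite{Gro82}, \cite{LaSc06} and \cite{Buc07}. Non-orientable manifolds are handled by passing to a double covering. Consequently there is an absolute constant $c_0>0$ such that $E(g)\ge c_0E(g_0)$ on every closed manifold covered by an irreducible symmetric space of non-compact type.
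\end{remark}

\section{Non-constant weights for $SL_N$}\label{SLN}

Admissibility constrains $\cR(W)$, not $W$ itself. One can therefore put more weight on the roots for which $y_\alpha$ is small, provided that $\cR$ averages out the excess. We do this for $G=SL_N(\F)$.

Here $\p$ is the space of traceless Hermitian matrices and $\a$ consists of the diagonal ones. The space $\p_{ij}:=\p_{e_i-e_j}$ consists of the matrices supported in the entries $(i,j)$ and $(j,i)$. For $0\le x\le1$ put
$$w(x):=\frac\lambda{\lambda+6x(1-x)}=\frac9{25-16(2x-1)^2},\qquad\lambda:=\frac{27}{32}.$$
This function is convex, takes values in $(0,1]$ and satisfies $w(1-x)=w(x)$. Its mean is
$$\overline w=\tfrac9{20}\log3=0.49437\ldots<\tfrac12 .$$
In view of (\ref{TYPEA}), the choice $w_\alpha=w(x_\alpha)$ assigns to $\p_{ij}$ the weight $w_{ij}:=w(|i-j|/N)$. We also set $w_{ii}=w(0)$. By the symmetry of $w$, all rows of the matrix $(w_{ij})$ have the same mean $\overline w_N=\overline w+O(1/N)$.

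\begin{lem}\label{AVERAGE}
For these weights $\cR(W)\le(\overline w+C/N)\,I$, where $C$ is an absolute constant.
\end{lem}

\begin{proof}
Conjugation by a diagonal matrix with entries $\varepsilon_i=\pm1$ is an isometric automorphism of $\g$. It fixes $\a$ pointwise and acts on $\p_{ij}$ by $\varepsilon_i\varepsilon_j$. It commutes with $W$, hence with $\cR(W)$. So $\cR(W)$ preserves $\a$ and every $\p_{ij}$, and it suffices to bound
$$\langle\cR(W)\xi,\xi\rangle=\tr\big(W\,\cR(\xi\otimes\xi)\big)$$
on each of these spaces.

Let $\xi\in\p_{ij}$ be a unit vector. The traces of $\cR(\xi\otimes\xi)$ over $\a$ and over the various $\p_{kl}$ are non-negative and add up to $1$. They vanish when $\{k,l\}$ is disjoint from $\{i,j\}$. By Lemma \ref{STOCHASTIC}, the traces over $\a$ and $\p_{ij}$ are at most $2\delta$ and $2m\delta$, which are $O(1/N)$. Permuting the indices other than $i$ and $j$ shows that the trace over $\p_{ik}$ does not depend on $k\notin\{i,j\}$. The same holds for $\p_{jk}$. Thus, up to $O(1/N)$, the number $\langle\cR(W)\xi,\xi\rangle$ is a convex combination of the means of rows $i$ and $j$. It therefore equals $\overline w+O(1/N)$.

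Let $\xi={\rm diag}(\xi_1,\dots,\xi_N)\in\a$. Then $|\xi|^2=2mN\sum_i\xi_i^2$ and
$$\langle\cR(W)\xi,\xi\rangle=2m\sum_{i<j}w_{ij}(\xi_i-\xi_j)^2=\overline w_N|\xi|^2-2m\sum_{i,j}w_{ij}\xi_i\xi_j .$$
It remains to see that $(w_{ij})$ is positive semidefinite. Regard $w$ as a function on $\R/\mathbb Z$, and let $\|x\|$ be the distance from $x$ to $\mathbb Z$. Since $w'(1/2)=0$,
$$w(x)=w(\tfrac12)+\int_0^{1/2}(t-\|x\|)_+\,w''(t)\,dt .$$
For $t\le1/2$ the function $(t-\|x\|)_+$ is the autocorrelation of the indicator of an arc of length $t$, hence it is positive definite. As $w''\ge0$, so is $w$.
\end{proof}

\noindent
{\bf Proof of (c).}
Put $v=\overline w+C/N$. By Lemma \ref{AVERAGE} the pair $(w,v)$ is admissible for large $N$. As in the proof of Proposition \ref{LIMIT}, averages over the roots of functions invariant under $x\mapsto1-x$ tend to integrals over $[0,1]$. In particular $2n/h^2\to6$ and $\frac1n\tr W\to\overline w$, so that $\zeta\to0$.

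For $y=6x(1-x)$ and $w=\lambda/(\lambda+y)$ one has
$$(1-w)\log y+\phi(w)=\log(\lambda+y)-w\log\lambda .$$
Also $\lambda+y=\frac32\big(\frac{25}{16}-(2x-1)^2\big)$. It follows that
\begin{align*}
\lim_{N\to\infty}\log c(w,v)&=\int_0^1\log(\lambda+y)\,dx-\overline w\log\lambda-\log2\\
&=\log\tfrac32+\tfrac94\log\tfrac94+\tfrac14\log4-2+\tfrac9{20}\log3\,\log\tfrac{32}{27}-\log2\\
&=-0.03252\ldots
\end{align*}
Since $e^{-0.033}>0.967$, the statement follows. \qed

\section{Appendix: an elementary inequality}

\begin{lem}\label{CALCULUS}
Let $Q(x)=x(1-x)$ and let $I_z$ be defined by (\ref{IZ}). For $0<z\le1$ one has
$$I_z(\log Q)+2\ \ge\ \log\big(6\,I_z(Q)\big).$$
\end{lem}

\begin{proof}
For $z=1$ both sides vanish, so assume $z<1$. Direct integration gives
$$6\,I_z(Q)=1+\frac{(1-z)^2}{2-z},\qquad I_z(\log Q)+2=\frac{1-z}{2-z}\,\Theta(z),$$
where
$$\Theta(z)=\frac{z\log z}{1-z}-\frac{(1-z)\log(1-z)}z+\frac{2(1+z)\log(1+z)}z+1-4\log2 .$$
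Since $\log(1+t)\le t$, it is enough to show that $\Theta(z)\ge1-z$.

The logarithmic mean of $z$ and $1$ is at least their geometric mean. So the first term of $\Theta$ is at least $-\sqrt z$. The second is at least $(1-z)(1+z/2)$. The third equals $2+2\int_0^1\log(1+tz)\,dt$. It is concave in $z$, and so it lies above its chord $4\log2-(4\log2-2)(1-z)$. Adding up,
$$\Theta(z)-(1-z)\ \ge\ (1-z)\Big(\frac1{1+\sqrt z}+\frac z2-(4\log2-2)\Big).$$
Finally, with $t=\sqrt z$, one has
$$\frac1{1+t}+\frac{t^2}2\ \ge\ \frac{8-4t}9+\frac{t^2}2\ \ge\ \frac{64}{81}\ >\ 0.78\ >\ 4\log2-2 .\qedhere$$
\end{proof}

\end{document}
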